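\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Ms}{{\cal M}_s}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Power-law error bounds for the staggered magnetization
of the 2-d Heisenberg antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove error bounds for the extrapolations that determine the staggered
magnetization $\Ms$ of the spin $\frac12$ Heisenberg antiferromagnet on the
square lattice. In a staggered field $h$ the magnetization approaches $\Ms$
with an error $O(h^{1/9-o(1)})$. In the ground state of an $L\times L$ torus
the squared order parameter approaches $\Ms^2$ with an error
$O(L^{-1/5+o(1)})$. At temperatures $T\sim 1/L$ the leading term
$\Ms^2L^2/3T$ that chiral perturbation theory predicts for the staggered
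susceptibility is correct up to a relative error $O(L^{-1/10+o(1)})$. As a
consequence a quantum computer can find $\Ms$ to accuracy $\delta$ in a time
polynomial in $1/\delta$. The proof combines reflection positivity with the
Lee-Yang theorem for a randomly perturbed system.
\end{abstract}

Before doping, the cuprate superconductors are antiferromagnetic insulators.
In $\mbox{La}_2\mbox{CuO}_4$ each copper ion carries a spin $\frac12$, and
these spins form square lattices which hardly interact with one another
\cite{Man91}. A single layer is described by
\begin{equation}
H=J\sum_{\langle xx'\rangle}\vec S_x\cdot\vec S_{x'},\qquad J>0,
\end{equation}
with a sum over nearest neighbor bonds. We set $J$ and the lattice spacing
to one and take a periodic lattice of even side $L\ge4$ and volume $V=L^2$.
The staggered spin, the order parameter and the Hamiltonian in a staggered
field are
\begin{equation}
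\vec n_x=(-1)^{x_1+x_2}\vec S_x,\qquad \vec O=\frac1V\sum_x\vec n_x,\qquad
H_h=H-hVO^3 .
\end{equation}
Let $E_L(h)$ be the lowest eigenvalue of $H_h$. We write $E_L=E_L(0)$,
$p_L(h)=(E_L-E_L(h))/V$ and $p=\lim_{L\to\infty}p_L$. These functions are
even and convex, with slopes at most $\frac12$. The right derivative $m(h)$
of $p$ is the magnetization of the infinite system, and $\Ms=m(0)$ is the
spontaneous staggered magnetization.

Simulations reach $\Ms$ only through an extrapolation. For $T\sim1/L$,
chiral perturbation theory \cite{Has93} predicts that the staggered
susceptibility
$\chi_s=V\int_0^{1/T}d\tau\,\langle O^3(\tau)O^3(0)\rangle$ behaves as
\begin{equation}\label{chpt}
\chi_s(T,L)=\frac{\Ms^2L^2}{3T}\,\{1+O(1/L)\}.
\end{equation}
Wiese and Ying \cite{Wie94} fitted loop cluster data to this expansion and
obtained $\Ms=0.3074(4)$. The most precise recent simulations, due to Sandvik
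\cite{San26}, give $\Ms\approx0.30745$. Such fits assume the form of the
finite size corrections, and much less has been proved. Koma and Tasaki
\cite{Kom93,Tas19} showed that ground states obey
$\Ms^2\ge\liminf_{L}\langle\vec O^{\,2}\rangle$. Recently, Chadha, Wang,
Nosov, Scheer and Khalaf \cite{Cha26} proved N\'eel order, with the certified
bound $\liminf_L\langle(O^3)^2\rangle\ge7.63\times10^{-4}$. Together these
results give
\begin{equation}\label{pos}
\Ms\ge0.047 .
\end{equation}
They do not say how fast the accessible quantities approach $\Ms$. Here we
prove the following.

\medskip\noindent{\bf Theorem.} {\it For every $\alpha<1/9$ with $\alpha>0$
there is a constant $C_\alpha$ such that
\begin{equation}\label{thm1}
0\le m(h)-\Ms\le C_\alpha h^\alpha\qquad\mbox{for all }h>0 .
\end{equation}
For every $\alpha<1/10$ with $\alpha>0$ and every even $k\ge2$ there is a
constant $C_{\alpha,k}$ such that the zero field Gibbs state obeys
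\begin{equation}\label{thm2}
\left|\langle(O^3)^k\rangle-\frac{\Ms^k}{k+1}\right|\le
C_{\alpha,k}\,(T+L^{-2})^\alpha
\end{equation}
for all even $L\ge4$ and all $T\ge0$ with $T(\ln L)^2\le1$.}
\medskip

The difficulty is to exclude states of almost minimal energy whose order
parameter has a length $A$ different from $\Ms$. We add a weak field $u$ and
a weak penalty on $A^2$, so that a state of length $A$ gains the energy
$\ell_A(u)=Au-A^2$. Two competing lengths would then make the energy
nonanalytic in $u$. The penalty is not covered by the Lee-Yang theorem, but
it is the average effect of random fields which are covered. This strategy
is due to OpenAI \cite{Ope26}. There it is used, with replicas and harmonic
limits of the pressure, to prove the convergence in (\ref{thm2}), without a
rate, for the 3-d ferromagnet at low positive temperature. What is added here
is a quantitative version for the antiferromagnet down to $T=0$. It rests on
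an operator form of the infrared bound, an approximation of the energy by a
harmonic function with an explicit error, and an iteration over scales. No
statement of ref.\cite{Ope26} is used.

Besides (\ref{pos}) we need three standard consequences of reflection
positivity \cite{Dys78,Fro78,Ken88,Bjo22}. Let
$\lambda(q)=4-2\cos q_1-2\cos q_2$. An even function $f(q)$ acts on lattice
functions as a Fourier multiplier, and $(\cdot,\cdot)$ denotes the sum over
sites. With $n^a_q=V^{-1/2}\sum_xe^{iqx}n^a_x$ we put
\begin{equation}
Q^a[f]=(n^a,fn^a)=\sum_qf(q)\,n^a_{-q}n^a_q,\qquad Q[f]=\sum_{a=1}^3Q^a[f].
\end{equation}
Then $Q^a[f]\ge0$ for $f\ge0$, $Q^a[1]=V/4$ and
$H=\frac12Q[\lambda]-\frac32V$. The first result is Gaussian domination,
\begin{equation}\label{gd}
H_h-E_L(h)\ \ge\ (y,\lambda n^a)-\tfrac12(y,\lambda y)
\end{equation}
for each component $a$ and every real lattice function $y$. The second is the
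infrared bound in the zero field Gibbs state,
\begin{equation}\label{irT}
\langle n^a_{-q}n^a_q\rangle\le T/\lambda(q)+C/\sqrt{\lambda(q)},\qquad q\ne0 .
\end{equation}
The third concerns the lowest eigenvalue $E[w]$ of
\[
H[w]=-\sum_{\langle xx'\rangle}w_xw_{x'}\,\vec n_x\cdot\vec n_{x'}
-h\sum_xw_x^2\,n^3_x
\]
with real weights $w_x$. A reflection through bonds divides the torus into
two halves. If $w^\pm$ are the symmetric extensions of $w$ from these halves,
then
\begin{equation}\label{rp}
E[w]\ge\tfrac12\left(E[w^+]+E[w^-]\right).
\end{equation}
These results apply because a rotation of one sublattice by $\pi$ about the
2-axis turns $n^3_x$ into $S^3_x$ and a bond into
$-S^1\otimes S^1-S^3\otimes S^3-(iS^2)\otimes(iS^2)$, which contains only
real matrices. For $a=2$, (\ref{gd}) follows from the case $a=1$ by a
rotation about the 3-axis. Throughout, $C$ denotes constants which may depend
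on fixed exponents, but not on $L$, $T$, $h$ or the small parameters $\eta$
and $\delta$ introduced below.

First we bound the finite size effects of the energy, using a chessboard
argument with sine weights like those of ref.\cite{Gen09}. The quantity
$E[w]-V^{-1}E_L(h)\sum_xw_x^2$ vanishes for constant $w$. Minimize it over
all $w$ with values in a given finite set, and choose a minimizer with the
fewest bonds on which $w_x\ne w_{x'}$. If there were such a bond, we could
reflect through it. By (\ref{rp}) both $w^\pm$ would be minimizers, and one
of them would have fewer such bonds. Hence
$H[w]\ge V^{-1}E_L(h)\sum_xw_x^2$ for every $w$.

Given two tori of sides $L$ and $L'$, let $L_0=\min(L,L')$. Take
$w_x=\sin(\pi x_1/L_0)\sin(\pi x_2/L_0)$ for $0<x_1,x_2<L_0$ and $w_x=0$
elsewhere. Then $H[w]$ is the same operator on both tori. Its expectation in
the symmetric ground state of the torus $L'$ is
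\[
\frac{E_{L'}(h)}{L'^2}\sum_xw_x^2+\frac c2\sum_{\langle xx'\rangle}
(w_x-w_{x'})^2,\qquad c=\langle\vec n_x\cdot\vec n_{x'}\rangle\le\frac34 .
\]
The last sum is at most $2\pi^2L_0^{-2}\sum_xw_x^2$. Exchanging $L$ and $L'$
shows that the two energy densities differ by at most $3\pi^2/4L_0^2$.
Therefore, for all $h$,
\begin{equation}\label{cas}
|p_L(h)-p(h)|\le16/L^2 .
\end{equation}

Next we turn (\ref{gd}) into an operator form of the infrared bound. For
commuting Hermitian operators $Y=(Y_1,\dots,Y_d)$, a measurement with
variance $\nu$ and outcome $y$ is described by
$G_y=(2\pi\nu)^{-d/4}\exp(-|Y-y|^2/4\nu)$. One has $\int dy\,G_y^2=1$ and
$\int dy\,G_y^2\,(Y-y)_i(Y-y)_j=\nu\delta_{ij}$. In a joint eigenbasis one
sees that $\int dy\,G_yXG_y$ is the average of
$e^{i\theta\cdot Y}Xe^{-i\theta\cdot Y}$ over independent centered Gaussian
variables $\theta_i$ of variance $1/4\nu$. Taylor's formula then gives
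\begin{equation}\label{meas}
\Big\|\int dy\,G_yXG_y-X\Big\|\le\tfrac12\,
\Ex\,\big\|[\theta\cdot Y,[\theta\cdot Y,X]]\big\| .
\end{equation}
Let $Y$ consist of the components of $n^a$ in a real orthonormal basis of the
modes with $0<\lambda\le\Lambda$. Their number is $d\le CV\Lambda$. For
$X=H_h$ with $|h|\le1$ the double commutator has norm at most $C|\theta|^2$,
so the energy changes by at most $Cd/\nu$. The right side of (\ref{gd})
equals $\frac12(Y,\lambda Y)-\frac12(Y-y,\lambda(Y-y))$. We place (\ref{gd})
between two factors $G_y$, integrate over $y$ and choose
$\nu=\Lambda^{-1/2}$. For every $\Lambda>0$ and $|h|\le1$ this yields
\begin{equation}\label{irop}
Q^a[\lambda\,1_{\lambda\le\Lambda}]\le2\,(H_h-E_L(h))+CV\Lambda^{3/2}.
\end{equation}

We now introduce the penalized system. Let $\eta>0$ be small, assume
$L\ge\eta^{-5}$, and put
\begin{equation}
s=\eta^9,\qquad\epsilon=\eta^7,\qquad\phi=(s-\epsilon\lambda)_+,\qquad
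\psi=\epsilon\,(8-\lambda)\,1_{\lambda\le\eta^6},
\end{equation}
where $t_+=\max(t,0)$. Define
\begin{equation}
{\cal H}(u)=H+Q^3[\phi]+Q^1[\psi]+Q^2[\psi]-suVO^3 ,
\end{equation}
and for real $u$ write its lowest eigenvalue as $E_L-sVP(u)$. The mode $q=0$
gives $Q^3[\phi]\ge sV(O^3)^2\ge sV(2bO^3-b^2)$ for every real $b$. With
(\ref{cas}) we obtain the upper bound
\begin{equation}\label{up}
P(u)\le s^{-1}p\big(s(u-2b)\big)+b^2+C\eta .
\end{equation}

Lower bounds come from trial states. For a state $\sigma$ let
$A=|\sigma(\vec O)|\le\frac12$ and $D=\sigma(\vec O^{\,2})-A^2$, and let
$g=(\phi+\psi)1_{q\ne0}$. Rotating $\sigma$ so that $\sigma(\vec O)$ points
along the 3-axis shows that
\begin{equation}\label{low}
P(u)\ge\ell_A(u)-R(\sigma),\qquad
R(\sigma)=\frac{\sigma(H)-E_L+\sigma(Q[g])}{sV}+\frac{8\epsilon}{s}\,D\ \ge0 .
\end{equation}
In the ground state of $H_h$, summing (\ref{irop}) over dyadic shells gives
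\[
\sum_{0<\lambda\le\Lambda}\langle n^a_{-q}n^a_q\rangle\le CV\sqrt\Lambda .
\]
In the zero field Gibbs state (\ref{irT}) gives the same bound with an
additional term $CVT\ln L$. Since $\phi\le s1_{\lambda\le\eta^2}$ and
$\psi\le8\epsilon1_{\lambda\le\eta^6}$, both states obey
\begin{equation}\label{fluc}
\langle Q[g]\rangle\le C\eta sV,
\end{equation}
provided that $T\ln L\le\eta^3$ in the second case.

Our first trial state is a ground state in a field. Let $0<h\le s$ and
$V\ge1/(\eta h)$. For $h'>0$ the ground state of $H_{h'}$ is unique, as one
sees from the Perron-Frobenius theorem after turning the field into the
1-direction. Hence $p_L$ is smooth there. Because $0\le p_L'\le\frac12$, there
is an $h'\in[h,2h]$ with $p_L''(h')\le1/2h$. By rotation invariance the
transverse susceptibility is $p_L'(h')/h'\le1/2h$ as well. By the Schwarz
inequality, the variance of $VO^a$ is at most $\frac12$ times the geometric
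mean of its total susceptibility and of
$\langle[VO^a,[H_{h'},VO^a]]\rangle\le CV$. Thus
$D\le C/(V\sqrt h)\le C\eta^3$.

This state has $A=\mu:=p_L'(h')$. By (\ref{cas}) and $p(h')\ge\Ms h'$, its
excess energy density is $h'\mu-p_L(h')\le2h(\mu-\Ms)_++16\eta h$. We also
bound $\mu$ by the difference quotients of $p_L$ on $[h/2,h]$ and $[2h,4h]$.
Altogether there is a number $\mu\in[0,\frac12]$ such that, for all $u$,
\begin{equation}\label{field}
\begin{gathered}
m(h/2)-C\eta\le\mu\le m(4h)+C\eta,\\
P(u)\ge\ell_\mu(u)-\frac{2h}{s}(\mu-\Ms)_+-C\eta .
\end{gathered}
\end{equation}
Taking $h=s$ here and $b=0$ in (\ref{up}) shows that $|P(u)|\le C$ for
$0\le u\le4$.

To study the analytic properties of $P$ we remove a small part of the
exchange interaction and generate it again, slightly modified, with random
fields. The functions
\[
f_3=(\epsilon\lambda-s)_+,\qquad
f_1=f_2=\epsilon\,(8-\lambda)\,1_{\lambda>\eta^6}
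\]
are nonnegative and vanish at $q=0$. From $f_3=\epsilon\lambda-s+\phi$,
$f_1=8\epsilon-\epsilon\lambda-\psi$ and $Q^a[1]=V/4$ we get
\begin{equation}\label{ident}
(1-2\epsilon)H+Q^3[f_3]-Q^1[f_1]-Q^2[f_2]={\cal H}(0)-(\epsilon+s/4)V .
\end{equation}
Let $\xi^a$ be the result of applying $\sqrt{2f_a}$ to a lattice function of
independent random signs, independently for $a=1,2,3$. Then
$\Ex\,(\xi^a,n^a)^2=2Q^a[f_a]$. For complex $z$ and a small time step $\tau$
put
\begin{equation}
B(z)=e^{-\tau[(1-2\epsilon)H+c_0]}\;e^{i\sqrt\tau\,(\xi^3,n^3)}\;
e^{\sqrt\tau\,[(\xi^1,n^1)+(\xi^2,n^2)]}\;e^{\tau szVO^3},
\end{equation}
with $c_0=(\epsilon+s/4)V-E_L$. By (\ref{ident}),
$\Ex B(z)=1-\tau({\cal H}(z)-E_L)+O(\tau^{3/2})$ at fixed $L$. Let $Z(z)$ be
the trace of a product of $t_0/\tau$ independent copies of $B(z)$. For every
realization of the signs,
\begin{equation}\label{ly}
Z(z)\ne0\qquad\mbox{for }\re z>0 .
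\end{equation}

This is a form of the quantum Lee-Yang theorem \cite{Asa70,Suz71,Rue71}, and
we recall the argument. In the rotated frame, label the basis states by their
sets $I$ of down spins. To an operator $X$ assign the polynomial
$\sum_{I,I'}X_{II'}\prod_{x\in I}\zeta_x\prod_{x\in I'}\zeta'_x$. Call $X$
admissible if it is invertible and this polynomial has no zero when all
variables lie in the open unit disc. On one site, the factor $e^{zS^3}$ gives
a multiple of $1+e^{-z}\zeta\zeta'$. The random factors lie in $SU(1,1)$ and
give $(a+b\zeta')+\zeta(\bar b+\bar a\zeta')$ with $|a|^2-|b|^2=1$, where the
first bracket has the larger modulus. So all these factors are admissible. A
bond factor $e^{-t\vec S_1\cdot\vec S_2}$ with $t\ge0$ gives a multiple of
\[
(1+\zeta_1\zeta_1')(1+\zeta_2\zeta_2')+c\,(1+\zeta_1\zeta_2)(1+\zeta_1'\zeta_2'),
\qquad c\ge0 .
\]
The ratio of the two products is $\Gamma(\zeta_1)/\Gamma(\zeta_2')$, where
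$\Gamma(\zeta)=(1+\zeta\zeta_1')/(1+\zeta\zeta_2)$ maps the unit disc onto a
convex set avoiding zero. The ratio is therefore never zero or negative, and
the bond factor is admissible.

Summing over an index replaces $a+b\zeta+c\zeta'+d\zeta\zeta'$ by $a+d$.
Suppose the former has no zero for $|\zeta|<1$ and $|\zeta'|<\varrho$, with
$\varrho>1$. Setting $\zeta'=\varrho\zeta$ and taking the product of the roots
gives $\varrho|d|\le|a|$ and $a\ne0$, so $a+d\ne0$. A factor $e^{tVO^3}$ with
$\re t>0$ supplies such a margin $\varrho$. Hence $Xe^{tVO^3}X'$ is admissible
if $X$ and $X'$ are. By Hurwitz's theorem an invertible limit of admissible
operators is admissible. This covers $XX'$ and, through the Trotter formula,
$e^{-tH}$ for $t\ge0$. The last field factor in the product supplies the
margin for the trace, which proves (\ref{ly}).

Two moments of $Z$ are controlled by $P$. For $t_0$ large enough and then
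$\tau$ small enough we claim that
\begin{align}
\Ex\,|Z(z)|^4&\le\exp\{4t_0sV(P(\re z)+C\eta)\},\label{mom4}\\
\Ex\,|Z(u_1)Z(u_2)Z(u_3)|&\ge\exp\{t_0sV(P(u_1)+P(u_2)+P(u_3)-\eta)\}.
\label{mom3}
\end{align}
Here $z$ is any point of the rectangle $0<\re z\le4$, $|\im z|\le2$, and
$u_1,u_2,u_3\in(0,4]$ are given. As $\tau\to0$, the expectation of a product
of factors $Z$ and $\bar Z$ converges to $\Tr e^{-t_0K}$ on a tensor product
of replicas, uniformly for bounded arguments. The Hermitian part of $K$ is
\begin{equation}\label{rep}
\sum_j\big({\cal H}^{(j)}(\re z_j)-E_L\big)+\sum_{i<j}\sum_a\pm2W^a_{ij},
\qquad W^a_{ij}=(n^{a(i)},f_a\,n^{a(j)}).
\end{equation}
For three factors $Z(u_j)$ the operator $K$ is itself Hermitian. Use as a
trial state the product of the normalized ground state projectors of the
${\cal H}(u_j)$. Each projector is invariant under rotations about the 3-axis,
and under a unit translation combined with a rotation by $\pi$ about the
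1-axis. Hence $\langle\vec n_x\rangle$ does not depend on $x$. Since
$f_a(0)=0$, every $W^a_{ij}$ has zero expectation, and (\ref{mom3}) follows.

For (\ref{mom4}) we need a lower bound on (\ref{rep}) with four replicas. Put
$\vartheta=17\eta$. In a basis where all $n_x^{a(j)}$ are diagonal we may
apply (\ref{gd}) to the replica $i$, with
$\lambda y=\mp2\vartheta^{-1}f_an^{a(j)}$. This gives
\[
\vartheta\,(H^{(i)}-E_L)\pm2W^a_{ij}\ \ge\
-2\vartheta^{-1}Q^{a(j)}[f_a^2/\lambda].
\]
For $a=3$ we have $Q^3[f_3^2/\lambda]\le2\epsilon^2V$. For $a=1,2$ let
$\Lambda_k=4^k\eta^6$. Then
$f_a^2/\lambda\le64\epsilon^2\sum_{k\ge0}\Lambda_k^{-2}\lambda\,
1_{\lambda\le4\Lambda_k}$, and (\ref{irop}) gives
\[
Q^a[f_a^2/\lambda]\le137\,\eta^2(H-E_L)+C\eta^{11}V .
\]
Since $274\eta^2/\vartheta\le\vartheta$, in all cases
\begin{equation}\label{cross}
\vartheta\,(H^{(i)}-E_L)+\vartheta\,(H^{(j)}-E_L)\pm2W^a_{ij}\ge-C\eta sV .
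\end{equation}
Each replica occurs in nine such terms. With $u=\re z$, what remains of it is
\[
(1-9\vartheta)({\cal H}(u)-E_L)+9\vartheta\,({\cal H}(u)-H)
\ge-sV(P(u)+C\eta),
\]
because ${\cal H}(u)-H\ge-2sV$ and $|P(u)|\le C$. Thus the Hermitian part of
$K$ is at least $-4sV(P(u)+C\eta)$. This bounds $\|e^{-t_0K}\|$, and for large
$t_0$ the dimension $16^V$ is absorbed in the error. This proves (\ref{mom4}).

Now reweight the finitely many realizations by $|Z(u_1)Z(u_2)Z(u_3)|$, denote
the new expectation by $\tilde\Ex$, and put
$U(z)=\tilde\Ex\ln|Z(z)|/(t_0sV)$. By (\ref{ly}) this function is harmonic for
$\re z>0$. The inequalities of Jensen and H\"older give
\[
t_0sV\,U(z)\le\tfrac14\ln\Ex|Z(z)|^4+\tfrac14\sum_j\ln\Ex|Z(u_j)|^4
-\ln\Ex\prod_j|Z(u_j)| .
\]
Jensen's inequality for $\prod_j|Z(u_j)|^{-1}$ gives
$t_0sV\sum_jU(u_j)\ge\ln\Ex\prod_j|Z(u_j)|$. Inserting (\ref{mom4}) and
(\ref{mom3}), we find that for any three points $u_j\in(0,4]$ there is a
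harmonic function with
\begin{equation}\label{harm}
U(z)\le P(\re z)+C\eta\ \mbox{ on the rectangle},\qquad
U(u_j)\ge P(u_j)-C\eta .
\end{equation}

This lets us continue information about $P$ towards smaller $u$. Let
$\frac1{50}\le b\le\frac12$ and $\eta\le\delta\le1$, and suppose that
\begin{equation}\label{hyp}
P(u)\le\ell_b(u)+\delta\ \mbox{ on }[2b,2b+2],\qquad
P(2b+1)\ge\ell_b(2b+1)-\delta .
\end{equation}
We show that there is an absolute constant $\kappa\in(0,1)$, and for each
$\gamma\in(0,1)$ a number $r_\gamma\in(0,\frac1{50})$, such that for
$0<r\le r_\gamma$
\begin{align}
P(b/2)&\le\ell_b(b/2)+C\delta^\kappa,\label{far}\\
P(2b-r)&\le\ell_b(2b-r)+C\delta^{1-\gamma},\label{near}\\
P(2b+r)+P(2b-r)-2P(2b)&\le C(r^2\delta^{1-\gamma}+\eta).\label{curv}
\end{align}
Take $u_1=2b+1$ in (\ref{harm}) and expand
$U(z)-\ell_b(\re z)=\re\sum_{k\ge0}a_k(z-u_1)^k$ with real $a_0$. Then
$|a_0|\le C\delta$. The function is at most $C\delta$ for $|z-u_1|<1$, and at
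most $C$ for $|z-u_1|<1+2b$. Carath\'eodory's inequality states that an upper
bound $c$ in a disc of radius $\varrho$ implies
$|a_k|\le2(c-a_0)\varrho^{-k}$ for $k\ge1$. Using it for both discs and taking
a weighted geometric mean gives
\[
|a_k|\le C\delta^{1-\gamma}(1+2b)^{-\gamma k}.
\]
Choose $r_\gamma$ with $1+r_\gamma<(26/25)^\gamma$. Then $U-\ell_b$ and its
second derivative are at most $C\delta^{1-\gamma}$ in modulus on
$[2b-r_\gamma,2b+r_\gamma]$. With $u_{2,3}=2b\pm r$, (\ref{harm}) gives
(\ref{near}) and (\ref{curv}). For (\ref{far}) take $u_2=b/2$. Its distance
$1+3b/2$ from $u_1$ is smaller than $(1+2b)^{1-\kappa}$, uniformly in $b$,
if $\kappa$ is small enough. So the same estimate applies with
$\gamma=1-\kappa$.

We can now prove (\ref{thm1}). Write $\Delta(h)=m(h)-\Ms$ and
$F(t)=P(2\Ms+t)-\ell_{\Ms}(2\Ms+t)$. We shall use
\begin{equation}\label{alg}
\begin{gathered}
\ell_{\Ms+d}(2\Ms+t)-\ell_{\Ms}(2\Ms+t)=td-d^2,\\
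F(t)\le t\,\Delta(st)+C\eta\qquad(t\ge0),
\end{gathered}
\end{equation}
where the second line is (\ref{up}) with $b=\Ms$. In this part $L$ may be as
large as we like, and it does not enter any constant. In particular we may
use (\ref{field}) with a field $h\le s$ so small that $\Delta(4h)\le\eta$.
This gives
\begin{equation}\label{line}
P(u)\ge\ell_{\Ms}(u)-C\eta,\qquad0\le u\le4 .
\end{equation}

We begin with a crude but explicit bound. For small $\delta$ consider
$s_k=\delta^9(\delta/4)^k$ with $0\le k\le\lceil1/\delta\rceil$. The intervals
$[\delta s_k/2,2s_k]$ do not overlap, so for one of the values $s=s_k$ we have
$m(2s)-m(\delta s/2)\le\delta$. The corresponding $\eta$ is at most $\delta$.
Let $b$ be the number $\mu$ in (\ref{field}) for $h=\delta s$. By (\ref{pos}),
$b\ge\frac1{50}$. From (\ref{up}) and (\ref{field}) we see that (\ref{hyp})
holds with $C\delta$ in place of $\delta$. Since
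\[
\ell_{\Ms}(b/2)-\ell_b(b/2)=(b-\Ms)(\Ms+b/2),
\]
(\ref{far}) and (\ref{line}) imply $b-\Ms\le C\delta^\kappa$. Therefore
\begin{equation}\label{crude}
\Delta\big(\delta^9(\delta/4)^{\lceil1/\delta\rceil+1}\big)\le C\delta^\kappa .
\end{equation}

An iteration improves this to a power law. Fix a small $\omega>0$ and put
$\gamma=\omega/4$ and $\iota=9(1+2\omega)$. Suppose that, for some
$c\in(0,1]$ and a small $\delta$,
\begin{equation}\label{ind}
\Delta(2c\,\delta^\iota)\le\delta .
\end{equation}
Choose $s=c\,\delta^\iota$, so that $\eta\le\delta^{1+2\omega}$, and
$r=\delta^\omega$. By (\ref{alg}) and (\ref{line}), (\ref{hyp}) holds with
$b=\Ms$ and $C\delta$ in place of $\delta$. Moreover $F(0)\le C\eta$ and
$F(-r)\ge-C\eta$. Hence (\ref{curv}) gives
\[
F(r)\le C(r^2\delta^{1-\gamma}+\eta).
\]
On the other hand, use (\ref{field}) with $h=rs/8$ and write $\mu=\Ms+d$. Then
$\Delta(rs/16)-C\eta\le d\le\delta+C\eta\le r/4$, and
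\[
F(r)\ge rd-d^2-\tfrac14rd_+-C\eta\ge\tfrac12rd_+-C\eta .
\]
Comparing the two bounds we obtain
\[
\Delta(rs/16)\le C(r\delta^{1-\gamma}+\eta/r)\le C\delta^{1+3\omega/4}
\le\delta^{1+\omega/2}.
\]
All of this is valid for $\delta\le\delta_0(\omega)$, independently of $c$.
With $\delta'=\delta^{1+\omega/2}$ we also have
$2c\,\delta'^{\,\iota}\le rs/16$. Since $\Delta$ is increasing, (\ref{ind})
therefore passes from $\delta$ to $\delta'$. By (\ref{crude}) we can choose
$c$ so that it holds for $\delta_0$. It then holds for all
$\delta_k=\delta_0^{(1+\omega/2)^k}$. For
$2c\,\delta_{k+1}^\iota\le h\le2c\,\delta_k^\iota$ we conclude that
\[
\Delta(h)\le\delta_k\le(h/2c)^{1/[\iota(1+\omega/2)]}.
\]
The exponent tends to $1/9$ as $\omega\to0$, and larger fields are covered by
$\Delta\le\frac12$. This proves (\ref{thm1}).

For (\ref{thm2}) we put $\eta=(T+L^{-2})^{1/10}$, which we may assume to be
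small. Then $L\ge\eta^{-5}$ and $T\ln L\le\sqrt T\le\eta^3$. The Gibbs state
$\rho$ has $\rho(H)-E_L\le TV\ln2\le\eta sV$. To give its order parameter a
definite direction and length, we measure $O^1$, $O^2$ and $O^3$ in turn, each
with variance $\nu=1/V$. This produces a random conditional state $\sigma$,
which is our second trial state. By (\ref{meas}), for every operator $X$,
\[
|\Ex\,\sigma(X)-\rho(X)|\le\frac V8\sum_a\|[O^a,[O^a,X]]\| .
\]
A commutator with $VO^a$ replaces one spin by another one-site operator of
norm at most $\frac12$. For any such operators $X_x$ and $X'_x$ one has
$\|(X,fX')\|\le V\max|f|/4$. Hence the right side is at most $C\max|f|$ for
$X=Q[f]$, and at most $C$ for $X=H$. For $X=(\vec e\cdot\vec O)^k$ with a unit
vector $\vec e$ it is at most $C/V$.

Directly after $O^a$ has been measured with outcome $y_a$, the mean of
$(O^a-y_a)^2$ is $1/V$. By (\ref{meas}) the later measurements add at most
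$C(1+\Ex|y_a|)/V\le C/V$. Thus $\Ex D\le C/V$, and with (\ref{fluc}) we get
\begin{equation}\label{ER}
\Ex\,R(\sigma)\le C\eta .
\end{equation}

Fix a small $\gamma>0$. By (\ref{thm1}), $\Delta(4s)\le C\eta^{1-\gamma}$.
Therefore (\ref{alg}), and (\ref{field}) with $h=s$, show that (\ref{hyp})
holds with $b=\Ms$ and $\delta=C\eta^{1-\gamma}$. Let $r=r_\gamma$, and for a
given outcome write $A=\Ms+d$. We apply (\ref{low}) at one of three points.
For $d\ge0$ we take $u=2\Ms+1$ and find
\[
d/2\le d-d^2\le R(\sigma)+\delta .
\]
For $-r/2\le d<0$ we take $u=2\Ms-r$, and (\ref{near}) gives
\[
r|d|/2\le r|d|-d^2\le R(\sigma)+C\delta^{1-\gamma}.
\]
For $d<-r/2$ we take $u=\Ms/2$, and (\ref{far}) gives
\[
R(\sigma)\ge|d|\,(A+\Ms/2)-C\delta^\kappa\ge r\Ms/8\ge r|d|/8 .
\]
In every case $|d|\le C(R(\sigma)+\delta^{1-\gamma})$. With (\ref{ER}) it
follows that
\begin{equation}
\Ex\,|A-\Ms|\le C\eta^{(1-\gamma)^2}.
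\end{equation}
By rotation invariance $\rho((O^3)^k)$ is the average of
$\rho((\vec e\cdot\vec O)^k)$ over $\vec e$. In each conditional state,
$\sigma((\vec e\cdot\vec O)^k)$ differs from $(\vec e\cdot\sigma(\vec O))^k$
by at most $CD$, and the average of the latter over $\vec e$ is $A^k/(k+1)$.
Hence $\rho((O^3)^k)=\Ex A^k/(k+1)+O(1/V)$. Since $\gamma$ is arbitrary, this
proves (\ref{thm2}).

The theorem applies directly to the quantities measured in simulations. At
$T=0$ it gives
\begin{equation}\label{gs}
\langle\vec O^{\,2}\rangle=\Ms^2+O(L^{-\alpha})\qquad
\mbox{for every }\alpha<1/5 .
\end{equation}
The Binder ratio $\langle(O^3)^4\rangle/\langle(O^3)^2\rangle^2$ approaches
$9/5$ at the same rate. For the susceptibility we use the standard bound
\cite{Dys78}
\[
0\le\langle(O^3)^2\rangle-\frac{T\chi_s}{V}\le
\frac{\langle[O^3,[H,O^3]]\rangle}{12\,T}\le\frac{C}{TV}.
\]
When $TL$ stays between two positive constants, as in ref.\cite{Wie94}, we
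obtain
\begin{equation}\label{cub}
\chi_s(T,L)=\frac{\Ms^2L^2}{3T}\,\{1+O(L^{-\alpha})\}\qquad
\mbox{for every }\alpha<1/10 .
\end{equation}
This establishes the leading term of (\ref{chpt}). Finally, (\ref{thm1}) and
(\ref{cas}) enclose $\Ms$ in terms of two finite volume energies,
\begin{equation}\label{brack}
\frac{p_L(h)}{h}-\frac{16}{hL^2}-C_\alpha h^\alpha\ \le\ \Ms\ \le\
\frac{p_L(h)}{h}+\frac{16}{hL^2},\qquad0<\alpha<1/9 .
\end{equation}
An accuracy $\delta$ thus requires only that $L$ and $1/h$ be polynomial in
$1/\delta$. In the rotated frame $H_h$ belongs to the Suzuki-Fisher class. For
this class Bravyi, Gosset, Liu and Wong \cite{Bra26} have given a quantum
algorithm that estimates the ground state energy in a time polynomial in the
number of spins, the coupling strength and the inverse error. Hence the
staggered magnetization of the infinite lattice can be estimated to accuracy
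$\delta$ in quantum time polynomial in $1/\delta$.

To our knowledge these are the first proven rates of convergence for the
staggered magnetization of this model. They sharpen the one-sided asymptotic
inequality of ref.\cite{Kom93} to a two-sided estimate at finite $L$. They
also extend the positivity result of ref.\cite{Cha26} to a determination of
$\Ms$ with any prescribed accuracy. The exponents are not expected to be
optimal, since chiral perturbation theory predicts $\sqrt h$ in (\ref{thm1})
and $1/L$ in (\ref{gs}) and (\ref{cub}). The constants can in principle be
computed from the proof. We have not evaluated them, and our bounds add no
digit to the numerical values of refs.\cite{Wie94,San26}. The spin stiffness
and the spin wave velocity enter (\ref{chpt}) at relative order $1/L$, which
is below our error. Determining them in the same way requires sharper
estimates.

\end{document}
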